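\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\pa}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\Ob}{\overline{\Omega}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bJ}{\mathbf{J}}
\newcommand{\bH}{\mathbf{H}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title[Finitely many sources in anisotropic elasticity]
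{Finitely many sources and uniqueness for an inverse problem for the
anisotropic elastic wave equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the density and all 21 stiffness components of a smooth three
dimensional elastic medium are determined by the boundary traces of finitely
many waves, each recorded for a short time after its first arrival. This is a
formally determined problem. One of the two media being compared must have
minimizing rays, admit a convex function, and have its stiffness tensor outside
a proper algebraic set. No smallness or analyticity is assumed. The proof adapts
the wave front version of the Bukhge\u{\i}m--Klibanov method.
\end{abstract}
\maketitle

\section{Introduction and main results}

In what follows, $\Omega$ is a bounded open subset of $\R^3$ with smooth
boundary, $\|\cdot\|$ is the $L^2$ norm, and the dot product on $\C^3$ is
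bilinear. A stiffness tensor is an array $C$ with
$C_{ijkl}=C_{jikl}=C_{klij}$; these form a space of dimension 21. For
$p,q\in\C^3$ define the $3\times3$ matrices
\[
C[p,q]_{ik}=\sum_{j,l}C_{ijkl}\,p_jq_l,\qquad C[p]=C[p,p].
\]

A {\bf medium} $(\rho,C)$ consists of a real density and a real stiffness tensor
field on $\R^3$, smooth and bounded with all derivatives, such that $\rho$ and
the quadratic form of $C$ on symmetric matrices are uniformly positive. We also
require the largest eigenvalue $g(x,p)^2$ of $\rho^{-1}C[p]$, $g>0$, to be
simple for all $x$ and all real $p\ne0$. Thus the quasi-pressure (qP) wave is
faster than the shear waves. Nothing is assumed about the other two eigenvalues.
A force $f$ supported in $t\geq0$ generates the solution $u$ of the IVP
\begin{equation}\label{eq:ivp}
\Lc u:=\rho u_{tt}-\dv(C\nabla u)=f\quad\text{in }\R\times\R^3,
\qquad u=0\quad\text{for }t<0.
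\end{equation}

As a maximum of positive definite quadratic forms, $g^2$ has a positive definite
Hessian in $p$. The {\bf rays} are the projections of the Hamiltonian curves of
$g$ on $\{g=1\}$, and their velocity is $V=\nabla_pg$. They are the geodesics of
a complete Finsler metric, whose distance $d(y,x)$ is the least travel time. We
use the following standard facts \cite{BCS}. Any two points are joined by a
minimizing ray. If a ray from $y$ minimizes beyond $x\ne y$, then it is the only
minimizer from $y$ to $x$, and $d$ is smooth near $(y,x)$. Where $d(y,\cdot)$ is
differentiable, its gradient is the final covector of every minimizer.

Our sources are small and emit a spherical qP wave. We say that $u$ has a
{\bf front} at a point of the cone $t=d(y,x)$ if, near that point, $d(y,\cdot)$
is smooth and $u=(t-d(y,x))_+^6\,U(t,x)$ with $U$ smooth and non-zero.

\begin{defn}
Let $y\notin\Ob$. Let $a>0$ be so small that the ball $d(y,\cdot)\le3a$ misses
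$\Ob$ and $d(y,\cdot)$ is smooth on it away from $y$. A {\bf shot} at $y$ is a
force $f\in H^4(\R^4)$, supported in $\{d(y,x)\le t\le a\}$, whose wave has a
front at every point of the cone with $a<t<3a$.
\end{defn}

\begin{proposition}\label{prop:forward}
Shots exist for all such $y$ and $a$, and whether $f$ is a shot depends only on
the medium in the ball. The wave $u$ of a shot is $C^2$ and vanishes for
$t<d(y,x)$. If $\gamma:[0,\ell]\to\R^3$ is a minimizing ray from $y$, then $u$
has a front at $(t,\gamma(t))$ for $a<t<\ell$, and $C[\nabla_xd]U=\rho U$ on the
cone near that point.
\end{proposition}

Given $\delta>0$, a {\bf finite} set $E$, and a shot at each $y\in E$ with wave
$u_y$, we measure
\[
u_y(t,x)\quad\text{for } y\in E,\quad x\in\pa\Omega,\quad t<d(y,x)+\delta .
\]
The medium is known outside $\Omega$, and we ask whether these data determine it
inside. The data and the unknowns are both finitely many functions of three
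variables, so the problem is formally determined.

Our approach comes from Krishnan, Rakesh and Senapati \cite{KRS}, who recovered
lower order coefficients of a scalar wave operator by modifying the method of
Bukhge\u{\i}m and Klibanov \cite{BK}. They relate the unknown coefficients to
the trace of a wave on its front, control that trace by a Carleman estimate
whose weight is exponential in time, and separate the coefficients with a
diverse set of source locations. Other formally determined results for scalar
equations are due to Rakesh and Salo \cite{RS}, for potentials, and to Oksanen,
Rakesh and Salo \cite{ORS1,ORS2}, for the principal part.

Most work on elasticity uses sources on an open part of the boundary. See
\cite{SUV} for isotropic media, \cite{dHUV} for some parameters of transversely
isotropic media, and \cite{CNO,dHNZ} for fully anisotropic media that are
piecewise homogeneous. Ilmavirta, Salo, Schl\"uter and Windisch \cite{ISSW}
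recently showed that the Dirichlet-to-Neumann map determines a generic
$(\rho,C)$ on the boundary, and they record interior uniqueness as a conjecture.
Lassas, Ma, Oksanen, Salo and Zhai \cite{LMOSZ} determined a fully anisotropic
perturbation in a linearized scattering problem. Results with finitely many
measurements, such as \cite{IIY} for the isotropic system, prescribe
non-vanishing initial data throughout the body. We know of no earlier uniqueness
theorem for the nonlinear problem with a general smooth stiffness tensor and
finitely many exterior sources.

We need a geometric condition and an algebraic one.

\begin{defn}
A medium is {\bf admissible} if there is a smooth $\phi:\R^3\to\R$, with
$D=\{\phi\le0\}$ compact and with $\phi<0$, $\nabla\phi\ne0$ on $\Ob$, such that
\begin{itemize}
\item[(i)] $(\phi\circ\gamma)''>0$ for every ray $\gamma$ in $D$;
\item[(ii)] any two points of $D$ are joined by a ray in $D$, and every ray in
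$D$ is minimizing.
\end{itemize}
We fix $b$ with $\max_{\Ob}\phi<b<0$ and place the sources on $Y=\{\phi=b\}$.
\end{defn}

Let $C$ be a constant tensor. Its complex slowness surface is
$X=\{p\in\C^3:\det(C[p]-I)=0\}$. Given $\xi\in\C^3\setminus0$, call the line
$p+\C\xi$ regular if $z\mapsto\det(C[p+z\xi]-I)$ has simple roots and the
largest degree possible for this $\xi$. Let $X_\xi$ be the set of ordered pairs
of distinct points of $X$ lying on a common regular line. It is a finite
covering of the space of regular lines, so it is a complex manifold.

\begin{defn}
The tensor $C$ is {\bf non-degenerate} if
\begin{itemize}
\item[(N1)] the gradient of $\det C[p]$ does not vanish on $\C^3\setminus0$;
\item[(N2)] $X$ contains no line;
\item[(N3)] $X_\xi$ is connected for every $\xi\in\C^3\setminus0$.
\end{itemize}
\end{defn}

\begin{proposition}\label{prop:generic}
The degenerate tensors lie in the zero set of a non-zero polynomial.
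\end{proposition}

Here is our main result.

\begin{theorem}[Uniqueness for $\rho$ and $C$]\label{thm:main}
Suppose $(\rho,C)$ is an admissible medium and $C(x)$ is non-degenerate for
every $x\in\Ob$. For each $\delta>0$ there is an $r>0$ with the following
property. Let $E\subset Y$ be a finite set which comes within distance $r$ of
every point of $Y$, and choose a shot at each $y\in E$. Let
$(\acute\rho,\acute C)$ be any medium equal to $(\rho,C)$ outside $\Omega$. If
the waves in the two media satisfy
\[
u_y(t,x)=\acute u_y(t,x)\qquad
\text{for } y\in E,\quad x\in\pa\Omega,\quad t<d(y,x)+\delta,
\]
then $\acute\rho=\rho$ and $\acute C=C$.
\end{theorem}

We make some observations about the statement.
\begin{itemize}
\item There is no gauge. The second medium need not be admissible,
non-degenerate, or close to the first.
\item Every homogeneous medium is admissible, with $\phi=|x-x_*|^2-R^2$,
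$x_*\notin\Ob$ and $R$ large, and so are its small perturbations. By Proposition
\ref{prop:generic}, the theorem therefore applies to all media near a generic
homogeneous one, although it does not require nearness to a homogeneous medium.
\item A tensor with a plane of symmetry is degenerate, so the first medium
cannot be isotropic or orthorhombic in $\Ob$. Non-degeneracy is needed at every
point, and we do not claim that such fields are dense among all fields.
\item The number of sources depends on the first medium and on $\delta$. We do
not prove a stability estimate.
\end{itemize}

The shear characteristics may cross, which obstructs the usual Carleman
estimates. We avoid the crossings by tilting the weight of \cite{KRS} until its
level sets almost follow the qP front. An energy identity then handles every
wave except the qP waves travelling nearly with the front, and convexity handles
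those. For a function $\tau(x)$, the operator $\Lc$ in the variables
$s=t-\tau(x)$ and $x$ is
\begin{equation}\label{eq:P}
P=\rho\,\pa_s^2-\Dc\cdot C\Dc=M\pa_s^2+N\pa_s+L_0,
\qquad \Dc=\nabla-(\nabla\tau)\pa_s .
\end{equation}
Here $M=\rho I-C[\nabla\tau]$ and $L_0=-\dv C\nabla$ are symmetric, and
$Nw=\dv(C(w\otimes\nabla\tau))+(C\nabla w)\nabla\tau$ is skew-symmetric on
$L^2$. Constants hidden in $\lesssim$ do not depend on $\sigma$.

\begin{proposition}\label{prop:carleman}
Suppose $(\rho,C)$ is admissible. There are $\beta,K_0>0$ such that the
following holds for $\psi=e^{\beta\phi}$, $K\ge K_0$ and $y\in Y$. Let
$\Kc\subset\Ob$ be compact. Let $\acute P$ be the operator \eqref{eq:P} for
smooth $\acute\rho,\acute C,\acute\tau$ which agree with $\rho,C,d(y,\cdot)$ to
infinite order on $\Kc$. Then $\Kc$ has a neighborhood $\Oc$ such that
\[
\sigma\int e^{2\sigma(\psi-Ks)}\left(|\nabla_{s,x}w|^2+\sigma^2|w|^2\right)
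\lesssim\int e^{2\sigma(\psi-Ks)}|\acute Pw|^2
\]
for all $w\in C_c^2(\R\times\Oc)$ and all large $\sigma$.
\end{proposition}

From now on we fix this $\psi$ and a number $K\ge K_0$ with
\begin{equation}\label{eq:K}
K\delta/2>\max_{\Ob}\psi-\min_{\Ob}\psi .
\end{equation}
Let $x\in\Ob$ and let $(\eta,\ep)\in\R^3\times[0,\infty)$ be non-zero. For
$y\in Y$ put
\[
\xi=\eta+i\ep\nabla\psi(x),\qquad p=\nabla_xd(y,x).
\]
We say that $y$ {\bf sees} $(x,\eta,\ep)$ if $V(x,p)\cdot\xi\neq0$ and
$\det(C[\omega p+\xi]-\rho\omega^2I)$ has a simple root $\omega\ne0$ with
\begin{equation}\label{eq:sees}
\im\omega>K\ep\ \text{ if }\ep>0,\qquad\quad
\omega\in\R\ \text{ and }\ \pa_\ep\im\omega>K\ \text{ if }\ep=0.
\end{equation}
A simple real root of a real polynomial stays real under real perturbations, so
$\im\omega/\ep$ extends continuously to $\ep=0$. Hence \eqref{eq:sees} implies
$\im\omega\ge K'\ep$, for some $K'>K$, at all nearby values of $x,p,\eta,\ep$
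and of the real coefficients $\rho,C$.

Put $p'=p+\xi/\omega$, and let $e$ and $e'$ span the kernels of $C[p]-\rho I$
and $C[p']-\rho I$. To $y$ and $\omega$ we attach the linear functional on
$\C^{22}$
\begin{equation}\label{eq:A}
\mathcal A(\bar\rho,\bar C)=e'\cdot\left(\bar C[p',p]-\bar\rho I\right)e .
\end{equation}
It is the amplitude with which a perturbation $(\bar\rho,\bar C)$ of complex
frequency $\xi$ scatters the slowness $p$ into $p'$. Bars will always mark
perturbations, and $z^*$ is the complex conjugate of $z$. Borrowing the term
from \cite{KRS}, we call $E$ {\bf diverse} if, for every $(x,\eta,\ep)$, the
functionals from the points of $E$ which see it span the dual of $\C^{22}$.

\begin{proposition}\label{prop:diverse}
Under the hypotheses of Theorem \ref{thm:main}, there is an $r>0$ such that
every set $E\subset Y$ which comes within distance $r$ of each point of $Y$ is
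diverse.
\end{proposition}

The proof continues an identity analytically from the qP sheet to the other
sheets of $X$. The idea of linking the sheets through algebraic irreducibility
is due to de Hoop, Ilmavirta, Lassas and V\'arilly-Alvarado \cite{dHILV}.

We prove the theorem first and the propositions afterwards.

\section{Proof of Theorem \ref{thm:main}}

By Proposition \ref{prop:diverse} we may assume that $E$ is diverse. Define
\[
\bar\rho=\acute\rho-\rho,\qquad \bar C=\acute C-C,\qquad m=(\bar\rho,\bar C),
\]
and suppose $m\not\equiv0$. Subtract a constant from $\psi$ so that its maximum
on $\supp m$ is $0$, and let $\Kc=\Ob\cap\{\psi\ge0\}$. Since $\nabla\psi\ne0$
on $\Ob$, the media agree to infinite order on $\{\psi\ge0\}$.

In \cite{KRS} the relation on the front is pointwise, and a large parameter
absorbs the error terms. Our relation is only microlocal, and our estimates lose
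derivatives. We therefore choose a frequency scale at which $e^{\sigma\psi}m$ is
concentrated, and use the Carleman estimate only to get bounds that are
polynomial in this scale. The relation on the front will then contradict the
concentration.

\subsection{The two fronts}
Fix $y\in E$, omit it from the notation, and let $\tau=d(y,\cdot)$,
$\acute\tau=\acute d(y,\cdot)$ and $\bar\tau=\acute\tau-\tau$. Outside $\Omega$
we have $\Lc(u-\acute u)=0$, and $u-\acute u$ vanishes on $\pa\Omega$ for
$t<\tau+\delta$. Integrating the energy identity \eqref{eq:energy} over the
regions $\{x\notin\Omega,\ t<\min(t_1,\tau+\delta)\}$ gives
\begin{equation}\label{eq:outside}
u=\acute u\qquad\text{for }x\notin\Omega,\quad t<\tau(x)+\delta .
\end{equation}
Let $x\notin\Ob$ and $\ell=\min(\tau(x),\acute\tau(x))$. If $\ell\le3a$ then
clearly $\tau(x)=\acute\tau(x)$. Otherwise, by Proposition \ref{prop:forward},
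$(\ell,x)$ is in the support of one of the waves. By \eqref{eq:outside} it is in
the support of both, so $\ell\geq\max(\tau(x),\acute\tau(x))$. Hence
$\bar\tau=0$ outside $\Omega$. We claim that also
\begin{equation}\label{eq:fronts}
\acute\tau\text{ is smooth near }\Kc,\qquad \bar\tau=0\text{ on }\Kc.
\end{equation}

We use a topological argument of the kind in \cite{ORS1}. Let $S=\{\phi=b'\}$
with $b<b'<0$. By convexity, the ray in $D$ from $y$ to a point $y'\in S$ has
$\nabla\phi\cdot V>0$ at $y'$. In particular $S$ is a compact smooth surface.
Near $y'$ the function $\acute\tau=\tau$ is smooth. So the minimizer from $y$ to
$y'$ in the second medium has length $\tau(y')$ and final covector
$\nabla\tau(y')$. Its initial covector defines a continuous map from $S$ to the
sphere $\{g(y,\cdot)=1\}$. This map is locally injective because the rays cross
$S$ transversally. By invariance of domain its image is open, and it is also
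closed, so the map is onto. Thus every ray of the second medium from $y$
minimizes at least until it first meets $S$.

Now let $x\in\Kc$, and let $\gamma$ be the ray of the first medium from $y$
through $x$ to a point $y'\in S$. If $(\phi\circ\gamma)'\ge0$ at $x$, the arc
from $x$ to $y'$ lies in $\{\psi\ge0\}$. It is then the final part of the
minimizer from $y$ to $y'$ in the second medium. Otherwise the arc from $y$ to
$x$ lies in $\{\psi\ge0,\ \phi\le b\}$. It is then a ray of the second medium
which has not met $S$. In both cases $x$ is an interior point of a minimizer of
the second medium, reached at time $\tau(x)$. This proves \eqref{eq:fronts}. As
$\bar\tau=0$ on all of $\{\psi\geq0\}$, it vanishes to infinite order on $\Kc$.

Let $\Oc$ be a small neighborhood of $\Kc$ as in Proposition
\ref{prop:carleman}, away from the shot. On $\R\times\Oc$ define
\[
v(s,x)=u(s+\tau(x),x),\qquad w(s,x)=v(s,x)-\acute u(s+\acute\tau(x),x).
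\]
The function $w$ is $C^2$. It vanishes for $s\le0$, and also for
$x\notin\Omega$, $s<\delta$. It satisfies $\acute Pw=(\acute P-P)v=:F$, and a
direct computation gives
\begin{equation}\label{eq:F}
F=\bar\rho\,v_{ss}+J_s\nabla\acute\tau+(C\Dc v_s)\nabla\bar\tau-\dv J,
\qquad J=\bar C\Dc v-\acute C(v_s\otimes\nabla\bar\tau).
\end{equation}
Subtracting the two eikonal equations and using Taylor's formula, we obtain
\begin{equation}\label{eq:transport}
\tilde V\cdot\nabla\bar\tau=n(x)\cdot m\qquad\text{in }\Oc .
\end{equation}
Here $n$ is smooth, and the vector field
$\tilde V=\int_0^1\nabla_p\acute g(x,\nabla\tau+\vartheta\nabla\bar\tau)\,d\vartheta$
agrees with $V(x,\nabla\tau)$ to infinite order on $\Kc$. Regarding it as a
derivation and shrinking $\Oc$, we have $\tilde V^2\psi\ge c>0$ in $\Oc$.

\subsection{The frequency scale}
Let $\lambda_j=2^j\sigma$. Split $e^{\sigma\psi}m=\sum_{j\ge0}m_j$ by
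restricting its Fourier transform to $|\eta|<\lambda_0$ and to the shells
$\lambda_{j-1}\le|\eta|<\lambda_j$. Choose $j=j(\sigma)$ to maximize
$\lambda_j^3\|m_j\|$, and put
\[
h=1/\lambda_j,\qquad \ep=\sigma h=2^{-j},\qquad
f^\sigma=e^{\sigma\psi}f/\|m_j\|\quad\text{for any function }f.
\]
The maximum of $\psi$ on $\supp m$ is $0$. So for every $c>0$,
\begin{equation}\label{eq:scale}
e^{-c\sigma}\lesssim\|e^{\sigma\psi}m\|_{H^2}\lesssim h^{-3}\|m_j\|
\lesssim h\sigma^4 .
\end{equation}
The middle inequality follows from the choice of $j$, and the last from
$\|e^{\sigma\psi}m\|_{H^k}\lesssim\sigma^k$ for $k=0,4$. We conclude that
\begin{equation}\label{eq:log}
\log(1/h)=o(\sigma),\qquad
e^{-c\sigma}/\|m_j\|=O(h^\infty)\quad\text{for every }c>0.
\end{equation}
We pass to a sequence $\sigma\to\infty$ along which $j$ is constant or tends to
infinity, and write $\ep_0=\lim\ep$.

We use the semiclassical Weyl calculus in $x$, as in \cite{Zw}, with symbols
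bounded uniformly in $\ep$. A sequence of functions is {\bf tempered} if its
norm is $O(h^{-k})$ for some $k$. It is $O(h^k)$ {\bf at}
$\varrho_0\in T^*\R^3$ if its image under $\Op(\chi)$ has norm $O(h^k)$ for some
$\chi\in C_c^\infty$ equal to $1$ near $\varrho_0$. For functions of $(s,x)$ the
norm includes integration in $s$.

By \eqref{eq:scale}, $(\pa^\alpha m)^\sigma$ is tempered for $|\alpha|\le2$. Let
$\zeta(x)$ be a cutoff equal to $1$ on $\{\psi\ge-c\}$ for some $c>0$, with
$\Ob\cap\supp\zeta\subset\Oc$. The operator $A=\tilde V+\frac12\dv\tilde V$ is
skew-symmetric, so
$\|(A-\sigma\tilde V\psi)Z\|^2\ge\sigma\int(\tilde V^2\psi)|Z|^2$. Hence, for
large $\sigma$,
\[
\sigma\|e^{\sigma\psi}f\|^2\lesssim\|e^{\sigma\psi}\tilde Vf\|^2,
\qquad f\in C_c^\infty(\Oc).
\]
Apply this to $\zeta\pa^\alpha\bar\tau$, $|\alpha|\le2$, and use the derivatives
of \eqref{eq:transport}. The commutators with $\pa^\alpha$ are absorbed after
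summing over $\alpha$, and the terms with $\nabla\zeta$ are handled by
\eqref{eq:log}. So $(\zeta\pa^\alpha\bar\tau)^\sigma$ is tempered for
$|\alpha|\le2$. By \eqref{eq:F}, $(\zeta F)^\sigma$ is tempered on $0<s<\delta$.

Next apply Proposition \ref{prop:carleman} to $\zeta(x)\zeta_1(s)w$, where
$\zeta_1=1$ for $s\le\delta/2$ and $\supp\zeta_1\subset(-\infty,\delta)$. The
derivatives of the cutoffs meet $\supp w$ only where $\psi-Ks$ is bounded above
by a negative constant; for $\zeta_1$ this is \eqref{eq:K}. Using \eqref{eq:log}
again, we find that
\begin{equation}\label{eq:tempered}
e^{-K\sigma s}(\zeta w)^\sigma\text{ and its first derivatives are tempered on }
0<s<\delta/2.
\end{equation}

\subsection{The relation on the front}
We claim that
\begin{equation}\label{eq:claim}
m^\sigma=O(h)\text{ at every }\varrho_0=(x_0,\eta_0)
\text{ with }(\eta_0,\ep_0)\neq0 .
\end{equation}
This will prove the theorem. Indeed, the semiclassical frequencies of $m_j$ lie
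in $|\eta|\le1$ if $j=0$, in which case $\ep_0=1$, and in
$\frac12\le|\eta|\le1$ otherwise. Since $m$ has compact support,
\eqref{eq:claim} and a partition of unity show that the part of $m^\sigma$ with
these frequencies is $O(h)$. But that part has norm $1$.

By \eqref{eq:log} we need only consider $x_0\in\supp m$ with $\psi(x_0)=0$. Let
$y\in E$ see $(x_0,\eta_0,\ep_0)$, with root $\omega_0$. By Proposition
\ref{prop:forward}, for $x$ near $x_0$ and some $s_0\in(0,\delta/2)$, the
function $v$ is smooth on $0\le s\le s_0$ and
\[
v=\frac{s^6}{6!}\,e(x)+O(s^7),\qquad C[p]e=\rho e,\quad e\ne0,\quad p=\nabla\tau .
\]
From now on $w,F,\bar\tau$ are multiplied by a cutoff which equals $1$ near
$x_0$ and has small support. This changes their equations only by tempered terms
supported away from $x_0$. Let $F_k=\pa_s^kF|_{s=0+}$ and
$\Pi=\bar C(e\otimes p)+\acute C(e\otimes\nabla\bar\tau)$. Then
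$J=-s^5\Pi/5!+O(s^6)$, so \eqref{eq:F} gives $F_k=0$ for $k<4$ and
\begin{equation}\label{eq:Fk}
F_4=\bar\rho e-\Pi\nabla\acute\tau-C(e\otimes p)\nabla\bar\tau,\qquad
F_5=\dv\Pi+\cdots.
\end{equation}
The omitted terms are linear in $(m,\nabla\bar\tau)$ and contain no derivatives
of it. Each $\pa_s^kF$ is a first order linear differential expression in
$(m,\nabla\bar\tau)$. Hence there is a $k_0$ such that
$\|\pa_s^kF^\sigma(s)\|=O(h^{-k_0})$ on $[0,s_0]$ for every $k$.

Put $T=ih\pa_s$ and $\Xi=-ih\nabla+i\ep\nabla\psi$. The symbol of $\Xi$ is
$\xi$, and $e^{\sigma\psi}h\nabla e^{-\sigma\psi}=i\Xi$. Therefore
\[
h^2e^{\sigma\psi}\acute Pe^{-\sigma\psi}=A_2T^2+A_1T+A_0,
\]
where the $A_k$ act in $x$. With $T$ replaced by $\omega$, the principal symbol
is the symmetric matrix
$A(\omega)=\acute C[\omega\nabla\acute\tau+\xi]-\acute\rho\omega^2I$. At $x_0$
it equals the same matrix for the first medium. So, near $(\varrho_0,\ep_0)$,
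its determinant has a smooth simple root $\omega(x,\eta,\ep)\ne0$ with
$\im\omega\ge K'\ep$, $K'>K$. There $A(\omega)$ has rank two, with a smooth null
vector $e'$, and $e'\cdot(\pa_\omega A)e'\ne0$.

We split off this root as in Taylor \cite{Tay}. We seek a row operator $B$ and a
scalar operator $\Lambda$, with principal symbols $e'^{\,\mathsf T}$ and
$\omega$, such that
\begin{equation}\label{eq:decouple}
\Lambda^2BA_2+\Lambda BA_1+BA_0=O(h^\infty)
\quad\text{microlocally near }\varrho_0 .
\end{equation}
Adding $h^kb_k$ and $h^kl_k$ to the two symbols changes the symbol of the left
side by $h^k(b_kA(\omega)+l_ke'^{\,\mathsf T}\pa_\omega A)+O(h^{k+1})$. The
expression in parentheses can be any row vector. So \eqref{eq:decouple} can be
solved order by order and the result summed asymptotically. We cut off the
symbol of $B$ near $\varrho_0$. We extend the symbol of $\Lambda$ by composing
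it with a smooth map of $T^*\R^3$ into a small ball about $\varrho_0$, equal to
the identity near $\varrho_0$ and constant outside a compact set. Then $\Lambda$
is invertible for small $h$, and its symbol has imaginary part at least
$K'\ep-O(h)$ everywhere.

Define
\[
Z=(BA_2T+\Lambda BA_2+BA_1)w^\sigma,\qquad G=h^2BF^\sigma,\qquad
Z_*=-\sum_{k<k_1}\Lambda^{-k-1}T^kG,
\]
where $k_1\geq k_0+8$. Since $w$ is $C^2$ and vanishes for $s\le0$, we have
$Z(0)=0$. By \eqref{eq:tempered} and \eqref{eq:decouple}, the function
$e^{-K\sigma s}((T-\Lambda)Z-G)$ is tempered and is $O(h^\infty)$ at
$\varrho_0$. Also
\[
(T-\Lambda)Z_*=G-\Lambda^{-k_1}T^{k_1}G=G+O(h^8).
\]
Lemma \ref{lem:ode} below, applied to $Z-Z_*$, gives $Z_*(0)=O(h^7)$ at
$\varrho_0$. We multiply by $-h^{-6}\Lambda^5$ and use \eqref{eq:Fk} to get
\begin{equation}\label{eq:relation}
BF_4^\sigma-\Lambda^{-1}B\,(\Xi\cdot\Pi^\sigma)
+hR\big(m^\sigma,(\nabla\bar\tau)^\sigma\big)=O(h)\quad\text{at }\varrho_0,
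\end{equation}
where $R$ is a pseudodifferential operator with bounded symbol. With
$p'=p+\xi/\omega_0$, the principal symbol of the left side at
$(\varrho_0,\ep_0)$ acts on $(m,\nabla\bar\tau)$ as
\begin{equation}\label{eq:symbol}
-e'\cdot\left(\bar C[p',p]-\bar\rho I\right)e
-e'\cdot\left(C[p',\nabla\bar\tau]+C[\nabla\bar\tau,p]\right)e .
\end{equation}

It remains to eliminate $\bar\tau$. We have
$(\nabla\bar\tau)^\sigma=ih^{-1}\Xi\bar\tau^\sigma$, and $\tilde V\cdot\Xi$ is
elliptic at $\varrho_0$ because $V\cdot\xi\neq0$. So \eqref{eq:transport} gives
\[
(\nabla\bar\tau)^\sigma=\Xi\,(\tilde V\cdot\Xi)^{-1}(n\cdot m^\sigma)+O(h^\infty)
\quad\text{at }\varrho_0,
\]
the inverse being a microlocal parametrix. The principal symbol here takes
values in $\C\xi=\C(p'-p)$, and
\[
e'\cdot\left(C[p',p'-p]+C[p'-p,p]\right)e=e'\cdot(C[p']-C[p])e=0 .
\]
Hence the second term of \eqref{eq:symbol} drops out. Thus \eqref{eq:relation}
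is a pseudodifferential equation for $m^\sigma$ alone, whose principal symbol at
$(\varrho_0,\ep_0)$ is $-\mathcal A$.

Since $E$ is diverse, 22 of these equations form a system which is elliptic at
$\varrho_0$. As $m^\sigma$ is tempered, a parametrix gives \eqref{eq:claim}.
This proves the theorem, given the following lemma.

\begin{lemma}\label{lem:ode}
Let $\sigma\to\infty$ with $\sigma h\leq1$ and $\log(1/h)=o(\sigma)$. Let
$\Lambda=\Op(l)$, where $l$ is scalar, uniformly bounded with all derivatives,
and $\im l\ge K'\sigma h-O(h)$ with $K'>K$. Let $Z\in C^1([0,s_0];L^2(\R^3))$.
Suppose $e^{-K\sigma s}Z$ and $e^{-K\sigma s}(ih\pa_s-\Lambda)Z$ are tempered,
and the latter is $O(h^{k+1})$ at $\varrho_0$. Then $Z(0)=O(h^k)$ at
$\varrho_0$.
\end{lemma}

\begin{proof}
Take $K<K''<K'$ and let $W=e^{-K''\sigma s}Z$. Then $W_s=\Theta W+R$, where
$\Theta=-i\Lambda/h-K''\sigma$, and $R$ is tempered and $O(h^k)$ at $\varrho_0$.
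By the sharp G\aa rding inequality, $\re\Theta\ge0$ for large $\sigma$.

Let $q(\varrho)=|\varrho-\varrho_0|^2$. Choose $r_0>0$ so that the cutoff in the
bound for $R$ equals $1$ on $\{q\le4r_0\}$, and choose $c_0>|\{q,\re l\}|$ on
that set. Put $s_1=\min(s_0,r_0/c_0)$. Since $K''>K$ and
$e^{-c\sigma}=O(h^\infty)$ for every $c>0$, there is an $s_*\in[s_1/2,s_1]$ with
$\|W(s_*)\|=O(h^\infty)$.

Take smooth non-increasing functions $\alpha_1,\alpha_2,\dots$, equal to $1$ on
$(-\infty,r_0]$ and to $0$ on $[2r_0,\infty)$, with $\alpha_{i-1}=1$ near
$\supp\alpha_i$. Let $\chi_i=\alpha_i(q-c_0s)$ and $X_i=\Op(\chi_i)$. The
symmetric part of $X_i(\pa_sX_i+[X_i,\Theta])$ has principal symbol
\[
\chi_i\left(\pa_s\chi_i-\{\chi_i,\re l\}\right)
=-\chi_i\,\alpha_i'(q-c_0s)\left(c_0+\{q,\re l\}\right)\ge0 .
\]
Using $\re\Theta\geq0$ and the sharp G\aa rding inequality again, for $i\geq2$
we get
\[
\frac{d}{ds}\|X_iW\|^2\ge-O(h)\|X_{i-1}W\|^2-O(h^\infty)\|W\|^2
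-\|X_iR\|^2-\|X_iW\|^2 .
\]
Gronwall's inequality, applied backward from $s_*$, gives
\[
\sup_{0\le s\le s_*}\|X_iW\|^2\lesssim
h\int_0^{s_*}\|X_{i-1}W\|^2\,ds+h^{2k}.
\]
Since $W$ is tempered, finitely many steps give $\|X_iW(0)\|=O(h^k)$.
\end{proof}

\section{The forward problem}

We prove Proposition \ref{prop:forward}. The energy density
$\mathcal E=\frac12(\rho|u_t|^2+\nabla u:C\nabla u)$ and the flux
$\mathcal F=(C\nabla u)u_t$ satisfy
\begin{equation}\label{eq:energy}
\pa_t\mathcal E-\dv\mathcal F=u_t\cdot\Lc u,\qquad
|\mathcal F\cdot p|\le g(x,p)\,\mathcal E .
\end{equation}
The inequality is Cauchy--Schwarz for the form $C$, applied to $\nabla u$ and
$u_t\otimes p$. Since $g(x,\nabla_xd)\le1$ almost everywhere, the usual energy
argument shows that supports spread with speed at most one for the distance $d$.
So $u=0$ for $t<\tau:=d(y,\cdot)$, and for $t<3a$ the wave depends only on the
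medium in the ball. The standard higher order energy estimates give
$u\in H^5_{\mathrm{loc}}(\R^4)\subset C^2$.

We recall the progressing wave expansion of Lax \cite{Lax}. Where $\tau$ is
smooth, the kernel of the matrix $M$ in \eqref{eq:P} is spanned by a unit vector
$e$. The series $\sum_{k\ge0}U_k(x)s_+^{6+k}/(6+k)!$ is a formal solution if and
only if
\begin{equation}\label{eq:recursion}
MU_k+NU_{k-1}+L_0U_{k-2}=0,\qquad k\ge0,\quad U_{-1}=U_{-2}=0.
\end{equation}
Equation $k$ determines the part of $U_k$ orthogonal to $e$. Since
$e\cdot N(\alpha e)=2\rho V\cdot\nabla\alpha+(e\cdot Ne)\alpha$, the $e$
component of equation $k+1$ is a linear ODE for $e\cdot U_k$ along the rays. So
the functions $e\cdot U_k$ may be prescribed freely on a level set of $\tau$,
and they determine the series. The ODE for $U_0$ is homogeneous, so $U_0$
vanishes nowhere on a ray if it is non-zero at one point of it. By Borel's lemma
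there is a function $v=s_+^6U$, with $U$ smooth, which has this expansion and is
supported in $0\le s\le a/3$. Then $\Lc v$ is smooth.

To construct a shot, note that $e$ can be chosen smoothly on the punctured ball,
which is simply connected. Take $v$ as above with $U_0$ nowhere zero. Let
$\chi(\tau)$ be $0$ for $\tau\le a/3$ and $1$ for $\tau\ge2a/3$, and put
$f=[\Lc,\chi]v$. Then $f$ has the required support and regularity. For $t<3a$
the function $\Lc(u-\chi v)=-\chi\Lc v$ is smooth, so $u-\chi v$ is smooth. It
vanishes for $t<\tau$, so it is $s_+^6$ times a smooth function which vanishes
on the cone. Hence $f$ is a shot.

Now let $f$ be any shot, let $\gamma$ be as in the proposition, and let
$2a<t_1<t_2<\ell$. The function $\tau$ is smooth on a narrow cone of rays about
$\gamma$, for $0<\tau\le t_2$. Near $(2a,\gamma(2a))$ the expansion of $u$
satisfies \eqref{eq:recursion}. Take $v$ supported in the narrow cone, with the
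same free data as $u$ on $\{\tau=2a\}$ near $\gamma(2a)$. Then $\Lc(u-v)$ is
smooth for $2a\le t<t_2$. The Cauchy data of $u-v$ at $t=2a$ vanish for
$\tau>2a$ and are smooth near $\gamma(2a)$. By uniqueness of the minimizer,
$\gamma(2a)$ is the only point of $\{\tau\le2a\}$ within distance $t_1-2a$ of
$\gamma(t_1)$. Finite speed of propagation now shows that $u-v$ is smooth near
$(t_1,\gamma(t_1))$. So $u$ has a front there, with amplitude parallel to $e$.
\qed

\section{Proof of Proposition \ref{prop:carleman}}

We omit the accents. Put
\[
\mu=1/K,\qquad \kappa=K\sigma,\qquad \theta=\nabla\tau+\mu\nabla\psi,
\]
and take $s-\mu\psi(x)$ as the new variable $s$. The weight becomes
$e^{-\kappa s}$, and the operator has the form \eqref{eq:P} with $\nabla\tau$
replaced by $\theta$. Let $Z=e^{-\kappa s}w$ and
$P_\kappa=M(\pa_s+\kappa)^2+N(\pa_s+\kappa)+L_0$. The symmetries of $M,N,L_0$
give
\begin{equation}\label{eq:multiplier}
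\re\langle P_\kappa Z,(\pa_s+\kappa)Z\rangle
=\kappa\langle M(\pa_s+\kappa)Z,(\pa_s+\kappa)Z\rangle
+\kappa\langle L_0Z,Z\rangle .
\end{equation}

We use the pseudodifferential calculus in $(s,x)$ with large parameter $\kappa$,
as in \cite[Chapter 28]{Hor}. Write $-i\omega$ and $i\eta$ for the symbols of
$\pa_s+\kappa$ and $\nabla$, so that $\im\omega=\kappa$. The principal symbol of
$P_\kappa$ is $C[\eta+\omega\theta]-\rho\omega^2I$. Let $\|\cdot\|_k$ be the
Sobolev norm with weight $(|\omega|^2+|\eta|^2)^{k/2}$, and note that
$\kappa\|Z\|_{1/2}^2\le\|Z\|_1^2$.

Consider a point $(x,\omega,\eta)$ with $x\in\Kc$, $|\omega|^2+|\eta|^2=1$ and
$\im\omega\ge0$. It is enough to prove
\begin{equation}\label{eq:micro}
\kappa\|\Op(\chi)Z\|_1^2\lesssim\|P_\kappa Z\|^2+\|Z\|_1^2
\end{equation}
for symbols $\chi(x,\omega,\eta)$, homogeneous of degree zero, supported in a
small conic neighborhood of that point. Indeed, such points form a compact set,
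so a finite partition of unity gives
$\kappa\|Z\|_1^2\lesssim\|P_\kappa Z\|^2+\|Z\|_1^2$ for $Z$ supported over a
neighborhood of $\Kc$. The last term is absorbed for large $\kappa$.

Suppose first that $|\omega|^2M+C[\eta]$ is positive definite at the point. Then
\eqref{eq:micro} follows by applying \eqref{eq:multiplier} to $\Op(\chi)Z$ and
using G\aa rding's inequality.

Now suppose that it is not positive definite. Then $\omega\ne0$ and
$|\eta|^2\le c_1|\omega|^2(g(x,\theta)^2-1)$. Write $\eta/\omega=z\nu$, where
$\nu$ is a real unit vector and $z=|\eta|/\omega$. Regarding $V=V(x,\nabla\tau)$
as a derivation, we obtain
\begin{equation}\label{eq:zsmall}
|z|^2\le2c_1\mu|V\psi|+O(\mu^2).
\end{equation}
Here and below, the constants $c_i$ are independent of $\beta$, while those in
$O(\cdot)$ may depend on it. All are uniform in $y\in Y$ and $x\in\Ob$. They
depend only on the first medium, because we compute at a point of $\Kc$.

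Let $Q(x,b)=g(x,\theta(x)+b)-1$, extended holomorphically to small $b\in\C^3$,
and let $q=\omega Q(x,\eta/\omega)$. By \eqref{eq:zsmall}, $q$ is defined near
our point when $\mu$ is small. Since the largest eigenvalue is simple, there is
a smooth matrix symbol $B$ of degree $-1$ with
$B\,(C[\eta+\omega\theta]-\rho\omega^2I)=qI$. As $q$ is real when $\kappa=0$, we
may write $q=q_0+i\kappa q_1$ with $q_0,q_1$ real and smooth. We have
$\kappa\{q_0,q_1\}=\im(\omega\,Q_b^*\cdot Q_x)$, and therefore
\[
\{q_0,q_1\}=\mathcal B(\mu,z):=\frac{G(z,z^*)-G(z^*,z)}{z^*-z},\qquad
G(z_1,z_2)=z_2\,Q_b(x,z_2\nu)\cdot Q_x(x,z_1\nu).
\]
The function $\mathcal B$ is smooth, so the formula holds for $\kappa=0$ too.
From $Q(x,0)=\mu V\psi+O(\mu^2)$ we get
\[
\mathcal B(\mu,0)=Q_b(x,0)\cdot Q_x(x,0)=\mu V^2\psi+O(\mu^2).
\]
When $\mu=0$ we have $Q_x(x,0)=0$. Then $G$ is divisible by $z_1z_2$, so
$|\mathcal B(0,z)|\le c_2|z|^2$. Together with \eqref{eq:zsmall}, this gives
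\[
\mathcal B(\mu,z)=\mathcal B(\mu,0)+\mathcal B(0,z)+O(\mu|z|)
\ge\mu\left(V^2\psi-c_3|V\psi|\right)-O(\mu^{3/2}).
\]
Since $V^2\phi>0$, we can fix $\beta$ so large that
\[
V^2\psi-c_3|V\psi|
=\beta e^{\beta\phi}\left(V^2\phi+\beta(V\phi)^2-c_3|V\phi|\right)>0
\quad\text{on }Y\times\Ob .
\]
We then fix $K_0$ so that $\{q_0,q_1\}>0$ whenever $\mu\le1/K_0$.

Let $Q_0,Q_1$ be symmetric quantizations of $q_0,q_1$, cut off away from
$\supp\chi$. Put $\chi_1=(|\omega|^2+|\eta|^2)^{1/2}\chi$ and
$Z'=\Op(\chi_1)Z$. By G\aa rding's inequality, for some $c,c'>0$,
\[
\|(Q_0+i\kappa Q_1)Z'\|^2\ge\kappa\langle i[Q_0,Q_1]Z',Z'\rangle
\ge c\kappa\|Z'\|^2-c'\kappa\|Z\|_{1/2}^2 .
\]
Finally, $(Q_0+i\kappa Q_1)\Op(\chi_1)-\Op(\chi_1B)P_\kappa$ has order one. So
the left side is bounded by a multiple of $\|P_\kappa Z\|^2+\|Z\|_1^2$, which
proves \eqref{eq:micro}. \qed

\section{Construction of a diverse set of locations}

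We prove Proposition \ref{prop:diverse}. The notion of seeing is homogeneous in
$(\eta,\ep)$ and open in $(y,x,\eta,\ep)$, and the functionals \eqref{eq:A} can
be chosen continuously. By compactness it is enough to fix $(x,\eta,\ep)$ and
show that the functionals from all $y\in Y$ span.

Dividing $C$ by $\rho$, which preserves non-degeneracy, we assume $\rho(x)=1$.
Let $\nu=\nabla\psi(x)$. The real surface $\Sigma=\{g(x,\cdot)=1\}\subset X$ is
strictly convex, with normal $V$. Every $p\in\Sigma$ equals $\nabla_xd(y,x)$ for
some $y\in Y$, as one sees by following the ray backward to $Y$. So we may vary
$p$ instead of $y$. With $z=1/\omega$, the equation for $\omega$ says that
$p+z\xi\in X$.

\begin{lemma}\label{lem:exists}
Some $p\in\Sigma$ sees $(x,\eta,\ep)$.
\end{lemma}

\begin{proof}
A real chord of $\Sigma$ is transversal to $\Sigma$ at both ends. In the first
two cases, therefore, only \eqref{eq:sees} has to be checked.

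Suppose $\eta$ is a multiple of $\nu$, so that $\xi=c\nu$ with $\im c=\ep$. Take
a chord from $p$ to $p'=p+\vartheta\nu$ with $0<\vartheta<1/K$. Then
$\omega=c/\vartheta$ and $\im\omega=\ep/\vartheta$, as required.

Suppose $\eta,\nu$ are independent and $\ep=0$. Choose $p_*\in\Sigma$ with
$V(p_*)\cdot\eta=0$ and $V(p_*)\cdot\nu>0$. Take a chord from $p$ to
$p'=p+\eta/\omega$ near $p_*$. Differentiating $g(p+\xi/\omega)=1$ gives
\[
\pa_\ep\im\omega=\frac{V(p')\cdot\nu}{V(p')\cdot(p'-p)} .
\]
The denominator is positive and tends to zero as the chord shrinks to $p_*$. So
a short chord satisfies \eqref{eq:sees}.

Finally, suppose $\eta,\nu$ are independent and $\ep>0$. Choose $p_*\in\Sigma$
with $V(p_*)$ orthogonal to $\eta$ and $\nu$. For $p\in\Sigma$ near $p_*$ and
small $z\in\C$, let $G(p,z)=(g(p+z\xi)-1)/z$, so that $G(p,0)=V(p)\cdot\xi$. The
tangent plane at $p_*$ is spanned by $\eta$ and $\nu$, and $\nabla_p^2g$ is
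positive definite on it. Hence $d_pG(p_*,0)$ is a real linear isomorphism onto
$\C$, and $G(p,z)=0$ has a smooth solution $p(z)\in\Sigma$ for small $z$.

By (N2), $p(z)$ is not constant on any open set. Differentiating $G(p(z),z)=0$,
we see that $G_z(p(z),z)$ cannot vanish on an open set either. So there is a
small $z$ with $\im(1/z)>K\ep$, $G_z(p(z),z)\ne0$ and $p(z)\ne p_*$. The root is
then simple, and $V(p(z))\cdot\xi\ne0$.
\end{proof}

By openness, all $p$ in an open subset of $\Sigma$ see $(x,\eta,\ep)$, and $p'$
depends analytically on $p$. Suppose their functionals all annihilate
$(\bar\rho,\bar C)\in\C^{22}$. The adjugate of a symmetric $3\times3$ matrix of
rank two with null vector $e$ is a multiple of $e\otimes e$, so
\begin{equation}\label{eq:pairs}
\adj(C[p']-I)\,\left(\bar C[p',p]-\bar\rho I\right)\,\adj(C[p]-I)=0 .
\end{equation}
A holomorphic function on $X$ which vanishes on an open part of $\Sigma$
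vanishes near that part. So \eqref{eq:pairs} holds on a non-empty open subset of
$X_\xi$, and by (N3) on all of $X_\xi$. The next lemma completes the proof of
Proposition \ref{prop:diverse}.

\begin{lemma}
Suppose {\rm(N1)} and {\rm(N2)} hold, and \eqref{eq:pairs} holds on $X_\xi$.
Then $\bar\rho=0$ and $\bar C=0$.
\end{lemma}

\begin{proof}
Use homogeneous coordinates $P=(p_0,p)\in\C^4$, identify $\xi$ with $(0,\xi)$,
and put
\[
\bL(P)=C[p]-p_0^2I,\quad \bJ=\adj\bL,\quad \Phi=\det\bL,\quad
\bH(P,z)=\bar C[p+z\xi,p]-\bar\rho p_0^2I .
\]
By (N1), the singular set of the projective surface $\Phi=0$ misses the plane
$p_0=0$, so it is finite. Hence $\Phi$ is irreducible and the cone
$\hat X=\{\Phi=0\}$ is normal. In particular, a regular function defined off a
subset of $\hat X$ of codimension two is the restriction of a polynomial.
Condition (N1) also implies that $C[\xi]$ has rank at least two, that
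$\Phi(P+z\xi)$ has degree five or six in $z$, and that the matrices $C[p]$ have
no common proper invariant subspace.

From $\bL\bJ=\Phi I$ we get a division rule for polynomial matrices $W$. If
$W\bL=0$ on $\hat X$ then $W=A\bJ$, and if $W\bJ=0$ on $\hat X$ then $W=A\bL$,
with $A$ polynomial in each case.

For $P\in\hat X$ consider
\[
W(P,z)=\frac{z\,\bJ(P+z\xi)\,\bH(P,z)\,\bJ(P)}{\Phi(P+z\xi)} .
\]
For generic $P$ the roots of the denominator are simple, and by \eqref{eq:pairs}
the numerator vanishes at each of them. The numerator has degree at most six in
$z$, so $W=W_0(P)+zW_1(P)$. By (N1) and (N2), $\Phi(P+z\xi)$ is not identically
zero in $z$ when $P\notin\C\xi$. Evaluating at two values of $z$ shows that
$W_0,W_1$ are regular on $\hat X\setminus\C\xi$. They are therefore homogeneous
polynomials, of degrees five and four.

Since $W_k\bL=0$ on $\hat X$, we have $W=(A_0(P)+zA)\bJ(P)$ with $A_0$ linear
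and $A$ constant. Multiplying on the left by $\bL(P+z\xi)$ and dividing once
more, we obtain the polynomial identity
\begin{equation}\label{eq:identity}
z\bH(P,z)=\bL(P+z\xi)(A_0(P)+zA)+(B_0(P)+zB)\bL(P),
\end{equation}
with $B_0$ linear and $B$ constant.

At $z=0$ this shows that $A_0$ preserves $\ker\bL$. So $A_0\bJ=l\bJ$ on the
smooth part of $\hat X$, where $l$ is regular and homogeneous of degree one. By
normality $l$ is a linear form, and the division rule gives $A_0=lI$. Let
$S(p)=C[p,\xi]+C[\xi,p]$, a symmetric matrix. The coefficients of $z^3$, $z^2$
and $z$ in \eqref{eq:identity} give
\[
C[\xi]A=0,\qquad \bar C[\xi,p]=lC[\xi]+S(p)A,\qquad
\bar C[p]-\bar\rho p_0^2I=lS(p)+\bL A+B\bL .
\]
By the second equation, $l=b\cdot p$ for some $b\in\C^3$. The $p_0^2$ terms in
the third give $B=\bar\rho I-A$, so
\[
\bar C[p]=(b\cdot p)S(p)+C[p]A-AC[p]+\bar\rho\,C[p].
\]
Taking antisymmetric parts, we find that $A+A^{\mathsf T}$ commutes with every
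$C[p]$, so it is scalar. But $C[\xi]A=0$ forces $A$ to have rank at most one.
Hence $A+A^{\mathsf T}=0$, and then $A=0$.

We now have $\sum_j\bar C_{ijkl}\xi_j=C[\xi]_{ik}b_l$, and the left side is
symmetric in $k,l$. If $b\ne0$, every row of $C[\xi]$ would be a multiple of
$b$, which is impossible. So $b=0$, $\bar C[\xi,p]=0$ and
$\bar C[p]=\bar\rho\,C[p]$. Taking $p=\xi$ gives $\bar\rho=0$, and then
$\bar C[p]=0$ for all $p$. Thus $\bar C_{ijkl}$ is antisymmetric in $j,l$ and
symmetric in $k,l$, so it is zero.
\end{proof}

\section{Appendix}

We prove Proposition \ref{prop:generic}. All tensors are complex here, and
generic means outside a proper algebraic subset.

\subsection*{Condition (N1)}
This says that $\det C[p]=0$ is a smooth plane sextic, which we call $\Gamma$.
At a singular point $p$, either $C[p]$ has rank at most one, or it has rank two
with null vector $e$ and $(e,p)$ is a singular point of the hypersurface
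$e\cdot C[p]e=0$ in $\mathbb P^2\times\mathbb P^2$. For $p\neq0$ the map
$e\mapsto e\otimes p+p\otimes e$ is injective, so $C\mapsto C[p]$ is onto the
symmetric matrices. The first alternative therefore imposes three conditions on
$C$ at each point of $\mathbb P^2$, and does not occur for generic $C$. Also,
the hypersurfaces form a linear system without base points, so Bertini's theorem
excludes the second alternative for generic $C$.

For the other two conditions, replace $I$ by a symmetric matrix $R$ and write
$\Phi_R(P)=\det(C[p]-p_0^2R)$. The set of pairs $(C,R)$ for which (N2) or (N3)
fails is constructible. This follows from Chevalley's theorem and the fact that,
for a morphism of varieties, the points with irreducible fibre form a
constructible set \cite[9.7.7]{EGA}. The failure set is invariant under linear
changes of coordinates in $\C^3$, and the orbit of $R=I$ is open. So it is
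enough to fix $C$ satisfying (N1) and prove (N2) and (N3) for generic $R$. As
before, the cone $\Phi_R=0$ is irreducible and normal for every $R$.

\subsection*{Condition (N2)}
Suppose $\det(C[p+z\xi]-R)\equiv0$. The coefficients of $z^6$ and $z^5$ show
that $\xi\in\Gamma$ and that $p$ is in the tangent plane to the cone over
$\Gamma$ at $\xi$. Such lines form a two parameter family independent of $R$. It
suffices to show that, for each of them, the set of such $R$ has dimension at
most three.

Replace $(p,R)$ by $(p/\lambda,R/\lambda^2)$ and let $\lambda\to\infty$. We see
that each asymptotic direction $R$ of this set satisfies
$\det(z^2C[\xi]-R)\equiv0$. In a basis with $C[\xi]=\mathrm{diag}(1,1,0)$, this
reads
\[
R_{33}=0,\qquad R_{13}^2+R_{23}^2=0,\qquad \det R=0.
\]
The first two equations define two linear spaces of dimension four, and the
determinant vanishes identically on neither. So the cone of asymptotic
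directions has dimension at most three, and hence so does the set itself.

\subsection*{Condition (N3)}
This says that the monodromy group $\mathcal G$ of the roots $z$ of
$\Phi_R(P+z\xi)$ is doubly transitive. There are six roots if $\xi\notin\Gamma$
and five otherwise, and $\mathcal G$ is transitive because $\Phi_R$ is
irreducible.

The group $\mathcal G$ contains the monodromy group of the projection of
$\Gamma$ from $\xi$. We apply a standard argument to the latter (compare
\cite{PS}). The curve has finitely many bitangent and inflectional lines. Any
other line through $\xi$ contributes a transposition or the identity. If $\xi$
lies on at most one of the special lines, the loop about that line is a product
of the other loops. The group is then transitive and generated by
transpositions, so it is the full symmetric group. This leaves finitely many
$\xi$, independent of $R$.

Fix one of these $\xi$. A finite set of loops induces the same permutations for
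all nearby $R$. So the good $R$ form an open constructible set, and we need only
find one of them. Let $R_0=u\otimes u$, where $c=u\cdot\adj(C[\xi])u\ne0$. Then
\[
\Phi_{R_0}(1,z\xi)=z^4\left(z^2\det C[\xi]-c\right).
\]
A normal surface is locally irreducible. Hence loops near this line permute the
four small roots transitively and fix the remaining roots. So $\mathcal G$ has
such a subgroup for all $R$ near $R_0$. If there are five roots, this proves
double transitivity.

Suppose there are six roots and $\mathcal G$ is not doubly transitive for any
$R$ near $R_0$. Then the stabilizer of the sixth root fixes the fifth, and
$\mathcal G$ preserves a pairing of the roots. The pairing defines a non-trivial
involution $\iota(P)=P+l(P)\xi$ of the cone $\Phi_R=0$, with $l$ rational and
homogeneous of degree one. Since $\Phi_R(\xi)\ne0$, $l$ is locally bounded, so
by normality it is a linear form. From $\iota^2=\mathrm{id}$ we get $l(\xi)=-2$,
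and then $\Phi_R\circ\iota=\Phi_R$. It follows that $\ker l$ is the kernel of
$d\Phi_R(\xi)$. So $\iota$ is independent of $R$ and acts only on $p$.

The coefficient of $p_0^4$ in $\Phi_R$ is $\operatorname{tr}(\adj(R)\,C[p])$. It
is $\iota$-invariant for an open set of $R$, so $C[\iota p]=C[p]$. Since
$e\cdot C[p]e=p\cdot C[e]p$, this gives $\iota^{\mathsf T}C[p]\,\iota=C[p]$.
Hence $C[p]$ is block diagonal in an eigenbasis of $\iota$, and $\det C[p]$ is
reducible. This contradicts (N1). \qed

\end{document}
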